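\documentclass[10pt,a4paper]{article}

\usepackage{mathptmx}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\calA}{\mathcal A}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calU}{\mathcal U}
\newcommand{\product}{[\cdot\,,\cdot]}
\newcommand{\la}{\lambda}
\newcommand{\veps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\tr}{\operatorname{tr}}
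\newcommand{\area}{\operatorname{area}}

\begin{document}
\begin{center}
{\LARGE\bf Local spectral theory for paranormal operators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{.8cm}\hrule\vspace*{.4cm}
\noindent{\bf Abstract}

\vspace*{.3cm}\noindent
The self-commutator of a paranormal operator $T$ in a Hilbert space may be indefinite, but it induces an inner product which is non-negative along the approximate eigensequences of $T^*T$. We show that this local sign condition suffices to extend the theorems of Putinar and Putnam on hyponormal operators: Every paranormal operator in a Hilbert space is subscalar and satisfies
$\pi\|T^*T-TT^*\|^2\le 4\|T\|^2\area\sigma(T)$.
In particular, it is normal if its spectrum has area zero, and selfadjoint if its spectrum is real. Putnam's inequality in its original form fails, whatever constant is used. We also prove that paranormal operators in arbitrary Banach spaces have Bishop's property $(\beta)$.
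\vspace*{.4cm}\hrule

\vspace*{.5cm}
\section*{Introduction}
A bounded operator $T$ in a complex Banach space is called {\it paranormal} if
$$
\|Tx\|^2\le\|T^2x\|\,\|x\|\quad\text{for all }x .
$$
This class goes back to \cite{ISY,F}. In a Hilbert space it contains the {\it hyponormal} operators, that is, those with $T^*T-TT^*\ge0$. Much less is known about the spectra of paranormal operators than about those of hyponormal ones.

Two theorems are central in the hyponormal case. C.R.\ Putnam \cite{Pm} estimated the self-commutator by the area of the spectrum, so that a hyponormal operator whose spectrum has area zero is normal. M.\ Putinar \cite{P84} proved that hyponormal operators are subscalar and hence have Bishop's property $(\beta)$. The latter result is the basis of the invariant subspace theorem of S.W.\ Brown \cite{B}. Both theorems have been carried over to intermediate classes, in particular to the class A, which is defined by $|T^2|\ge|T|^2$, see \cite{CY,JKL}. The work closest to ours is that of M.\ Ch\=o and T.\ Yamazaki \cite{CY}, who attach to each operator of class A a hyponormal operator with the same spectrum.

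For paranormal operators there is no single operator inequality of this kind to start from. T.\ Ando \cite{A} characterized them by the non-negativity of a quadratic operator pencil. Normality is known if the spectrum lies on the unit circle \cite{ISY} or is countable \cite{Q}, and isolated spectral points are treated in \cite{U}. If all translates $T-\la$ are paranormal, then $T$ has Dunford's property (C), which is weaker than $(\beta)$, see \cite{L}. Property $(\beta)$ for paranormal operators in Hilbert spaces was asserted in \cite{UT}, but the argument gives only the single-valued extension property (cf.\ the erratum to that paper). To the best of our knowledge it has remained open whether paranormal operators are subscalar, whether they have property $(\beta)$, and whether they are normal when the spectrum has area zero, even when it is real.

Our reading of paranormality as a sign condition comes from the theory of indefinite inner products. There, the sign of an inner product is tested only on the approximate eigensequences of an operator, and from this local information one obtains positivity on whole subspaces. This was done for selfadjoint operators in \cite{LMM} and for normal operators in Krein spaces by F.\ Philipp, V.\ Strauss and C.\ Trunk in \cite{PST}. In \cite{PST} the local sign condition is used to exclude approximate Jordan chains, and it leads to normality in a Hilbert space and to operator roots of quadratic pencils. Now, an operator $T$ in a Hilbert space is paranormal if and only if the inner product $[x,y]:=((T^*T-TT^*)Tx,Ty)$ satisfies
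$$
[x,x]\ge-\|(T^*T-\la)x\|^2\quad\text{for all $x$ and all }\la\in\R ,
$$
and this is a sign condition on the approximate eigensequences of $T^*T$. The theorems of \cite{LMM,PST} do not apply as they stand, since the sign is not strict and $T^*T$ need not be symmetric with respect to $\product$. But the passage from local to global positivity is still possible, and it is provided by an operator root.

In this way we answer all three questions in the affirmative. Our main tool is Theorem \ref{t:main}: Every paranormal operator $T$ in a Hilbert space can be written as $T=N-E$, where $N$ is hyponormal, $\sigma(N)=\sigma(T)$ and $E^*E\le N^*N-NN^*$. From this we deduce inequalities of Putnam and Berger--Shaw type (Theorems \ref{t:putnam} and \ref{t:bs}), a local version of the normality statement (Theorem \ref{t:local}) and the subscalarity of $T$ (Theorem \ref{t:subscalar}). The self-commutator of $T$ is estimated by the square root of the area of the spectrum, and this exponent is optimal.

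The final section is independent of Theorem \ref{t:main}. There we exclude approximate Jordan chains in a quantitative way and obtain property $(\beta)$ for paranormal, and more generally $k$-paranormal, operators in every Banach space.

\section{Some preparatory statements}
All spaces are complex. By $L(X)$ we denote the algebra of bounded operators in a Banach space $X$, and $(\calH,(\cdot\,,\cdot))$ is always a Hilbert space. We write $\Re T=(T+T^*)/2$ and $\Im T=(T-T^*)/2i$ for $T\in L(\calH)$. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_{HS}$ and planar Lebesgue measure by $\area$. Each $T\in L(\calH)$ is the orthogonal sum of a normal operator and a {\it completely non-normal} one, that is, an operator which is not normal on any non-zero reducing subspace. The operator $T$ is {\it $m$-multicyclic} if there are $x_1,\dots,x_m\in\calH$ such that the vectors $r(T)x_j$, where $r$ runs through the rational functions without poles in $\sigma(T)$, span a dense set.

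The next two lemmas are known. The first is due to Putnam, see \cite{Pm} and \cite{MP}. The second is D.\ Voiculescu's extension \cite{V} of the Berger--Shaw theorem \cite{BS}.

\begin{lemma}\label{l:putnam}
Let $N\in L(\calH)$ be hyponormal. Then
$$
\pi\|N^*N-NN^*\|\le\area\sigma(N).
$$
If $N$ is completely non-normal, then every open set which meets $\sigma(N)$ meets it in a set of positive area.
\end{lemma}

\begin{lemma}\label{l:voiculescu}
Let $N\in L(\calH)$ be hyponormal and let $E$ be a Hilbert--Schmidt operator such that $N-E$ is $m$-multicyclic. Then
$$
\pi\tr(N^*N-NN^*)\le m\cdot\area\sigma(N-E).
$$
\end{lemma}

We will also use the following standard fact.

\begin{lemma}\label{l:path}
Let $R_s\in L(X)$, $s\in[0,1]$, be a norm continuous family of operators, each of which is bounded below. If one of them is invertible, then all of them are.
\end{lemma}
\begin{proof}
The set of all $s$ for which $R_s$ is invertible is open in $[0,1]$. Let $s_n\to s$ with $s_n$ in this set. Since $R_s$ is bounded below, the norms $\|R_{s_n}^{-1}\|$ are bounded. Hence $\|R_{s_n}^{-1}(R_s-R_{s_n})\|<1$ for large $n$, and $R_s$ is invertible. So the set is also closed.
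\end{proof}

An operator $S\in L(X)$ is {\it generalized scalar} if there is a continuous unital algebra homomorphism $\Phi:C^\infty(\C)\to L(X)$ which maps the identity function to $S$. An operator is {\it subscalar} if it is similar to the restriction of a generalized scalar operator to a closed invariant subspace. Finally, $T\in L(X)$ has {\it property $(\beta)$} if the following holds for each open set $\calU\subset\C$ and all holomorphic functions $f_n:\calU\to X$: If $(T-z)f_n(z)\to0$ locally uniformly in $\calU$, then $f_n\to0$ locally uniformly in $\calU$. Subscalar operators have property $(\beta)$, see \cite{LN}.

\section{Spectra of non-negative type and operator roots}
In this section $A$ and $G$ are bounded selfadjoint operators in $\calH$, and
$$
[x,y]:=(Gx,y),\quad x,y\in\calH .
$$
In the terminology of \cite{LMM,PST}, a point $\la\in\sigma(A)$ is of positive type if $\liminf\,[x_n,x_n]>0$ whenever $\|x_n\|=1$ and $(A-\la)x_n\to0$. We need a variant in which the limit may vanish, but the error is controlled.

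\begin{definition}\label{d:type}
We say that the spectrum of $A$ is {\it of non-negative type to second order} with respect to $\product$ if
\begin{equation}\label{e:type}
[x,x]\ge-\|(A-\la)x\|^2\quad\text{for all }x\in\calH,\ \la\in\R .
\end{equation}
\end{definition}

The following lemma turns \eqref{e:type} into a single operator inequality. It can also be deduced from the operator Fej\'er--Riesz theorem \cite{RR}. We include a direct proof in which, as in \cite{KL} and \cite[Section 5]{PST}, an operator root is obtained from an invariant subspace in a Krein space.

\begin{lemma}\label{l:root}
If \eqref{e:type} holds, then there exists $Z\in L(\calH)$ such that
\begin{equation}\label{e:root}
\Re Z=A\quad\text{and}\quad Z^*Z\le A^2+G .
\end{equation}
\end{lemma}
\begin{proof}
Fix $\veps>0$. For $s\in[0,1]$ set $G_s:=sG+\veps^2$ and
$$
\calA_s:=\begin{pmatrix}A&I\\-G_s&A\end{pmatrix}.
$$
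This operator is selfadjoint in the Krein space $\calH\times\calH$ with the inner product $(x_1,y_2)+(x_2,y_1)$. By elimination of the second component we see that $\calA_s-\la$ is invertible whenever $(A-\la)^2+G_s$ is. For real $\la$, relation \eqref{e:type} gives
$$
(A-\la)^2+G_s=s\big((A-\la)^2+G\big)+(1-s)(A-\la)^2+\veps^2\ge\veps^2 .
$$
Thus $\calA_s$ has no real spectrum, and its Riesz projection $Q_s$ for the upper halfplane is norm continuous in $s$. The Krein space adjoint of $Q_s$ is the Riesz projection $I-Q_s$ for the lower halfplane. Therefore the subspace $\calL_s:=\ran Q_s$ is neutral.

Let $\Sigma$ be the set of all $s$ for which $\calL_s$ is the graph of some $K\in L(\calH)$. For $s\in\Sigma$ the neutrality of $\calL_s$ means $K^*=-K$, and its invariance means $AK-G_s=K(A+K)$. Hence
\begin{equation}\label{e:K}
\Re(A+K)=A,\qquad (A+K)^*(A+K)=(A-K)(A+K)=A^2+G_s .
\end{equation}
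In particular, $\|K\|\le c:=\|A\|+(\|A\|^2+\|G\|+\veps^2)^{1/2}$.

We have $0\in\Sigma$, since $\calA_0$ leaves the graphs of $\pm i\veps I$ invariant and acts on them as $A\pm i\veps$. Let $s\in\Sigma$ and $\|Q_t-Q_s\|<(1+c)^{-1}$. From $Q_tQ_s=Q_t(I-(Q_t-Q_s))$ we get $Q_t\calL_s=\calL_t$. Define $X_1,X_2\in L(\calH)$ by
$$
Q_t\binom{x}{Kx}=\binom{X_1x}{X_2x},\quad x\in\calH .
$$
Then $\|X_1-I\|\le(1+c)\|Q_t-Q_s\|<1$, so that $\calL_t$ is the graph of $X_2X_1^{-1}$ and $t\in\Sigma$. As $s\mapsto Q_s$ is uniformly continuous, finitely many such steps show $1\in\Sigma$.

By \eqref{e:K} we have found $Z_\veps$ with $\Re Z_\veps=A$ and $Z_\veps^*Z_\veps=A^2+G+\veps^2$. These operators remain bounded as $\veps\to0$. Every cluster point $Z$ in the weak operator topology satisfies \eqref{e:root}, because the norm of $\calH$ is weakly lower semicontinuous.
\end{proof}

\begin{remark}
With $W:=\Im Z$ the inequality in \eqref{e:root} reads $G-i(AW-WA)\ge W^2$. The quadratic form of the commutator tends to zero along every approximate eigensequence of $A$. So $\product$ becomes non-negative on all of $\calH$ after a correction which these sequences do not detect.
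\end{remark}

\section{Hyponormal companions of paranormal operators}
We now apply Lemma \ref{l:root} to the inner product from the introduction.

\begin{definition}
An operator $N\in L(\calH)$ is called a {\it companion} of $T\in L(\calH)$ if
\begin{equation}\label{e:comp}
NN^*\le T^*T=\Re(N^*T).
\end{equation}
\end{definition}

All our results in Hilbert spaces rest on the following theorem.

\begin{theorem}\label{t:main}
An operator $T\in L(\calH)$ is paranormal if and only if it has a companion. If $N$ is a companion of $T$ and
$$
E:=N-T,\qquad D:=N^*N-NN^*,
$$
then the following statements hold.
\begin{enumerate}
\item[{\rm (a)}] $T^*E+E^*T=0$ and $E^*E=N^*N-T^*T\le D$. In particular, $N$ is hyponormal and $\|N\|=\|T\|$.
\item[{\rm (b)}] $\|(N-z)^*x\|^2+\|Ex\|^2\le\|(N-z)x\|^2$ for all $x\in\calH$ and $z\in\C$.
\item[{\rm (c)}] $\sigma(N)=\sigma(T)$.
\end{enumerate}
\end{theorem}
\begin{proof}
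We first prove the equivalence, then (a) and (b), and finally (c).

{\bf 1. } If $N$ is a companion of $T$, then for all $x\in\calH$
$$
\|Tx\|^2=\Re(N^*Tx,x)\le\|N^*Tx\|\,\|x\|\le\|T^2x\|\,\|x\| .
$$
Conversely, let $T$ be paranormal. Set $A:=T^*T$ and $G:=T^*(T^*T-TT^*)T$, so that $A^2+G=T^{*2}T^2$. For $\la\in\R$ we have
\begin{equation}\label{e:ando}
\|(A-\la)x\|^2+(Gx,x)=\|T^2x\|^2-2\la\|Tx\|^2+\la^2\|x\|^2 .
\end{equation}
As observed in \cite{A}, the right hand side is non-negative for all $x$ and $\la$ precisely when $T$ is paranormal. Thus \eqref{e:type} holds, and Lemma \ref{l:root} yields $Z$ with $\Re Z=T^*T$ and $\|Zx\|\le\|T^2x\|$ for all $x$. The map $T^2x\mapsto Zx$ therefore extends to a contraction $V\in L(\calH)$. Put $N:=T^*V^*$. Then $NN^*=T^*V^*VT\le T^*T$ and $N^*T=VT^2=Z$. Hence $N$ is a companion of $T$.

{\bf 2. } Let $N$ be any companion of $T$. The equality in \eqref{e:comp} says $T^*E+E^*T=0$. Consequently,
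$$
N^*N=T^*T+E^*E\ge NN^*+E^*E .
$$
Together with $NN^*\le T^*T\le N^*N$ this proves (a). Statement (b) follows from (a) and the identity
$\|(N-z)x\|^2-\|(N-z)^*x\|^2=(Dx,x)$.

{\bf 3. } Let $z\in\rho(N)$. Then there is $\delta\in(0,1)$ with $\|(N-z)^*x\|\ge\delta\|(N-z)x\|$ for all $x$, and (b) gives $\|E(N-z)^{-1}\|^2\le1-\delta^2$. Hence $T-z=(I-E(N-z)^{-1})(N-z)$ is invertible.

Now let $z\in\rho(T)$. By (b) we have $\|Ex\|\le\|(N-z)x\|$ and thus $\|(T-z)x\|\le2\|(N-z)x\|$. So $N-z$ is bounded below. The operators $R_s:=N-z-sE$ satisfy
$$
\|R_sx\|\ge(1-s)\|(N-z)x\|,\quad s\in[0,1].
$$
Hence $R_s$ is bounded below for $s<1$, while $R_1=T-z$ is invertible. By Lemma \ref{l:path}, $R_0=N-z$ is invertible.
\end{proof}

\section{Self-commutators and the area of the spectrum}
In this section and the next, $N$ denotes a companion of the paranormal operator $T$, and $E$ and $D$ are as in Theorem \ref{t:main}.

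\begin{theorem}\label{t:putnam}
Let $T\in L(\calH)$ be paranormal. Then
\begin{equation}\label{e:putnam}
\|T^*T-TT^*\|\le2\|T\|\left(\frac{\area\sigma(T)}{\pi}\right)^{1/2}.
\end{equation}
In particular, $T$ is normal if $\area\sigma(T)=0$, and $T$ is selfadjoint if $\sigma(T)\subset\R$.
\end{theorem}
\begin{proof}
Set $a:=(\area\sigma(T)/\pi)^{1/2}$ and note that $a\le\|T\|$. Theorem \ref{t:main} and Lemma \ref{l:putnam} give $\|E\|^2\le\|D\|\le a^2$. Let $\|x\|=1$ and put $\nu:=\|N^*x\|$ and $\tau:=\|T^*x\|$. Then $\nu,\tau\le\|T\|$, $|\nu-\tau|\le a$ and
$$
\nu^2\le\|Tx\|^2\le\|Nx\|^2\le\nu^2+a^2 .
$$
On the one hand, $\tau^2-\|Tx\|^2\le\tau^2-\nu^2\le2\|T\|a$. On the other hand, $\|Tx\|^2-\tau^2\le\nu^2+a^2-\tau^2$. If $\nu\ge a$, then $\tau^2\ge(\nu-a)^2$ and the last expression is at most $2\nu a$. If $\nu<a$, it is at most $2a^2$. Hence $|\,\|Tx\|^2-\|T^*x\|^2|\le2\|T\|a$ in all cases, which is \eqref{e:putnam}.
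\end{proof}

\begin{corollary}
If the essential spectrum of a paranormal operator $T\in L(\calH)$ has area zero, then $T^*T-TT^*$ is compact.
\end{corollary}
\begin{proof}
Paranormality means that $T^{*2}T^2-2\la T^*T+\la^2\ge0$ for all $\la\in\R$, cf.\ \eqref{e:ando}. This property passes to the image of $T$ under a faithful unital representation of the Calkin algebra. Apply Theorem \ref{t:putnam} to this image.
\end{proof}

The next theorem localizes the normality statement. It provides a local spectral function for $T$ on $\calU$, namely the spectral measure of $T_0$.

\begin{theorem}\label{t:local}
Let $T\in L(\calH)$ be paranormal and let $\calU\subset\C\setminus\{0\}$ be an open set with $\area(\sigma(T)\cap\calU)=0$. Then $T$ is an orthogonal sum $T_0\oplus T_1$, where $T_0$ is normal and $\calU\subset\rho(T_1)$.
\end{theorem}
\begin{proof}
We may assume that $T$ is completely non-normal and have to show $\calU\subset\rho(T)$. Write $N=N_0\oplus N_1$ in $\calH=\calH_0\oplus\calH_1$ with $N_0$ normal and $N_1$ completely non-normal. For $x\in\calH_0$, Theorem \ref{t:main}(a) gives $\|Ex\|^2\le(Dx,x)=0$ and then
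$$
E^*N_0x=E^*Tx=-T^*Ex=0 .
$$
The subspace $\calM:=\ol{\ran N_0}$ reduces $N$, and we have shown that $T=N$ and $T^*=N^*$ on $\calM$. So $\calM$ reduces $T$ and $T|\calM$ is normal. It follows that $\calM=\{0\}$, that is, $N_0=0$. As $0\notin\calU$, Theorem \ref{t:main}(c) yields $\sigma(T)\cap\calU=\sigma(N_1)\cap\calU$. This set has area zero, and by Lemma \ref{l:putnam} it is empty.
\end{proof}

We turn to the Berger--Shaw theorem. The finite rank projections in the following proof are those used in \cite{V}.

\begin{theorem}\label{t:bs}
Let $T\in L(\calH)$ be paranormal and $m$-multicyclic. Then $T$ is a Hilbert--Schmidt perturbation of each of its companions, and
$$
\|T^*T-TT^*\|_{HS}\le3\|T\|\left(\frac{m\cdot\area\sigma(T)}{\pi}\right)^{1/2}.
$$
\end{theorem}
\begin{proof}
Choose polynomials $q_n$ with zeros in $\rho(T)$ such that $q_n$ divides $q_{n+1}$ and such that, at each point of a countable dense subset of $\rho(T)$, the order of vanishing of $q_n$ tends to infinity. With $x_1,\dots,x_m$ as in the definition of multicyclicity, let $P_n$ be the orthogonal projection onto the span of the vectors
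$$
T^lq_n(T)^{-1}x_j,\qquad 0\le l\le n+\deg q_n,\quad 1\le j\le m .
$$
The $P_n$ increase strongly to $I$, and $F_n:=(I-P_n)TP_n$ has rank at most $m$. By Theorem \ref{t:main}(a) and $\|N^*P_n\|_{HS}\ge\|P_nNP_n\|_{HS}$ we have
$$
\|EP_n\|_{HS}^2\le\|NP_n\|_{HS}^2-\|N^*P_n\|_{HS}^2\le\|(I-P_n)NP_n\|_{HS}^2=\|F_n+(I-P_n)EP_n\|_{HS}^2 .
$$
We expand the right hand side and subtract $\|(I-P_n)EP_n\|_{HS}^2$. Since the trace norm of $F_n$ is at most $m\|T\|$, we obtain
$$
\|P_nEP_n\|_{HS}^2\le m\|T\|^2+2m\|T\|\|E\| .
$$
Thus $E$ is a Hilbert--Schmidt operator, and Lemma \ref{l:voiculescu} gives $\pi\tr D\le m\cdot\area\sigma(T)$. Now
$$
T^*T-TT^*=(T^*T-NN^*)+NE^*+ET^* .
$$
The first summand is non-negative and is dominated both by $D$ and by $\|T\|^2$. Moreover, $\|E\|_{HS}^2\le\tr D$. Hence each of the three summands has Hilbert--Schmidt norm at most $\|T\|(\tr D)^{1/2}$.
\end{proof}

We close this section with two examples, in which $S$ is the unilateral shift in $\ell^2$ and $e$ is a unit vector in $\ker S^*$. The first shows that the exponent $1/2$ in \eqref{e:putnam} cannot be increased. In particular, there is no constant $C$ such that $\|T^*T-TT^*\|\le C\area\sigma(T)$ for all paranormal $T$.

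\begin{example}
Let $B:=3+\Re S$ and $N:=B+i\veps^2\Im S$, where $0<\veps<1$. This is the Toeplitz operator with symbol $3+\cos t+i\veps^2\sin t$. Its spectrum is a filled ellipse of area $\pi\veps^2$, and
$$
D=N^*N-NN^*=\veps^2(\cdot\,,e)e,\qquad\|N\|\le4,\qquad\|N^{-1}\|\le1/2 .
$$
Choose $\kappa>0$ such that $v:=(\veps+i\kappa)(N^*)^{-1}e$ is a unit vector, and set $E:=\veps(\cdot\,,e)v$ and $T:=N-E$. Then $E^*E=\Re(N^*E)=D$, and therefore
$$
T^*T=\Re(N^*T)=N^*N-D=NN^* .
$$
By Theorem \ref{t:main}, $T$ is paranormal, $\|T\|\le4$ and $\area\sigma(T)=\pi\veps^2$. As $\veps\to0$ we have $N\to B$ and $v\to iu$, where $u:=B^{-1}e/\|B^{-1}e\|$. Hence
$$
\veps^{-1}(T^*T-TT^*)=\veps^{-1}(NE^*+EN^*-EE^*)\;\longrightarrow\;i(\cdot\,,Be)u-i(\cdot\,,u)Be
$$
in norm. The limit is not zero, since $B^2e$ is not a multiple of $e$, so that $u$ and $Be$ are linearly independent.
\end{example}

\begin{example}
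The origin has to be excluded in Theorem \ref{t:local}. Define $T$ in $\ell^2\oplus\C$ by $T(x\oplus\xi):=((2+S)x+\xi e)\oplus0$. Then $\|T^*y\|=\|Ty\|$ for all $y\in\ell^2\oplus\{0\}=\ran T$. Thus $\|Tw\|^2\le\|T^*Tw\|\|w\|=\|T^2w\|\|w\|$ for all $w$, and $T$ is paranormal. The point $0$ is isolated in $\sigma(T)$, but $\ker T\neq\ker T^*$.
\end{example}

\section{Scalar extensions of paranormal operators}
Putinar's proof in \cite{P84} starts from the inequality $\|(T-z)^*x\|\le\|(T-z)x\|$, which is not available here. Instead, we insert $N-z=(T-z)+E$ in the right hand side of Theorem \ref{t:main}(b) and obtain
\begin{equation}\label{e:subst}
\|(N-z)^*x\|^2\le\|(T-z)x\|^2+2\Re\big((T-z)x,Ex\big),\quad x\in\calH,\ z\in\C .
\end{equation}
The additional term will be handled by integration by parts. Apart from this, we follow the construction in \cite{P84}.

Let $\Omega$ be the open disc with center $0$ and radius $\|T\|+1$. We write $\partial=\partial/\partial z$ and $\db=\partial/\partial\ol z$. By $\|\cdot\|_{k}$ we denote the $L^2$-Sobolev norm of order $k$ for $\calH$-valued functions on $\Omega$. All integrals are taken over $\Omega$ with respect to area.

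\begin{lemma}\label{l:apriori}
Let $T\in L(\calH)$ be paranormal. Then there exists $C>0$ such that
$$
\|f\|_0\le C\,\|(T-z)f\|_4\quad\text{for all }f\in C_c^\infty(\Omega,\calH).
$$
\end{lemma}
\begin{proof}
The constants $C_1,C_2,C_3$ below do not depend on $f$. Set $g:=(T-z)f$ and
$$
h_j:=(\ol z-N^*)\db^jf,\quad j=1,2 .
$$
We have $(T-z)\db^jf=\db^jg$. We apply \eqref{e:subst} to $x=\db^jf(z)$, integrate, and move all derivatives from $f$ to $g$. This gives
\begin{equation}\label{e:hj}
\|h_j\|_0^2\le\|\db^jg\|_0^2+2(-1)^j\Re\int\big(\partial^j\db^jg,Ef\big)\le C_1\|g\|_4\big(\|g\|_4+\|f\|_0\big).
\end{equation}
The function $u:=h_1-f$ has compact support in $\Omega$ and satisfies $\db u=h_2$. For compactly supported functions we have $\|\partial u\|_0=\|\db u\|_0$, so Poincar\'e's inequality yields $\|u\|_0\le C_2\|h_2\|_0$. Hence $\|f\|_0\le\|h_1\|_0+C_2\|h_2\|_0$, and by \eqref{e:hj}
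$$
\|f\|_0^2\le C_3\|g\|_4\big(\|g\|_4+\|f\|_0\big).
$$
This quadratic inequality for $\|f\|_0$ implies the assertion.
\end{proof}

\begin{theorem}\label{t:subscalar}
Every paranormal operator $T\in L(\calH)$ is subscalar. The generalized scalar extension can be chosen to act in a Hilbert space.
\end{theorem}
\begin{proof}
Let $\mathcal W$ be the Hilbert space obtained by completing $C^\infty(\ol\Omega,\calH)$ in the norm $\|\cdot\|_5$, and let $\calM$ be the closure of $(T-z)C^\infty(\ol\Omega,\calH)$ in $\mathcal W$. Multiplication by $\varphi\in C^\infty(\C)$ is an operator in $\mathcal W$ whose norm is at most a constant times $\|\varphi\|_{C^5(\ol\Omega)}$, and it leaves $\calM$ invariant. Therefore multiplication by $z$ induces a generalized scalar operator $\widetilde T$ in $\mathcal W/\calM$. Let $Jx\in\mathcal W/\calM$ be the class of the constant function with value $x\in\calH$. Then $J$ is bounded, and $JT=\widetilde TJ$ because $(T-z)x\in\calM$. It remains to show that $J$ is bounded below.

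Fix $\chi\in C_c^\infty(\Omega)$ with $\chi=1$ near $\{z:|z|\le\|T\|\}$. The Riesz--Dunford formula and Stokes' theorem give
$$
\int(\db\chi)(T-z)^{-1}=\pi I .
$$
Let $x\in\calH$, $f\in C^\infty(\ol\Omega,\calH)$ and $h:=x+(T-z)f$. Then
$$
\pi x=\int(\db\chi)(T-z)^{-1}h-\int(\db\chi)f=\int(\db\chi)(T-z)^{-1}h+\int\chi\,\db f .
$$
Since $(T-z)\chi\db f=\chi\db h$, Lemma \ref{l:apriori} yields $\|\chi\db f\|_0\le C\|\chi\db h\|_4$. Hence $\|x\|\le C'\|h\|_5$ with a constant $C'$ independent of $x$ and $f$. Taking the infimum over $f$ we arrive at $\|x\|\le C'\|Jx\|$.
\end{proof}

\section{Paranormal operators in Banach spaces}
Let $X$ be a Banach space and let $k\ge2$ be an integer. We call $T\in L(X)$ {\it $k$-paranormal} if
\begin{equation}\label{e:kpara}
\|Tx\|^k\le\|T^kx\|\,\|x\|^{k-1}\quad\text{for all }x\in X .
\end{equation}
For $k=2$ these are the paranormal operators. A central step in \cite{PST} is to conclude from the sign condition that a vector which is almost annihilated by a power of an operator is almost annihilated by the operator itself. The following lemma is a statement of the same kind, with \eqref{e:kpara} in place of the sign condition.

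\begin{lemma}\label{l:chain}
Let $T\in L(X)$ be $k$-paranormal and let $K\subset\C\setminus\{0\}$ be compact. Then there exists $C>0$ such that
$$
\|(T-z)x\|^3\le C\,\|x\|^2\,\|(T-z)^2x\|\quad\text{for all }x\in X,\ z\in K .
$$
\end{lemma}
\begin{proof}
The operators $R:=z^{-1}T$, $z\in K$, are $k$-paranormal and uniformly bounded. The constants $C_1,C_2$ below depend only on $k$ and on this bound. Set $y:=(R-I)x$ and $w:=(R-I)y$. It suffices to prove
\begin{equation}\label{e:goal}
\|y\|^3\le C_2\big(\|x\|+k\|y\|\big)^2\|w\| .
\end{equation}
We may assume that $a:=\|y\|>0$ and $\|x\|+ka=1$. For $s\ge0$ put $v_s:=x+sy$. Then $Rv_s=v_{s+1}+sw$, and by induction
$$
R^jv_s-v_{s+j}=\sum_{l=0}^{j-1}(s+l)R^{j-1-l}w .
$$
Let $\Delta:=[0,100/a]$. As $k\le1/a$, we obtain
\begin{equation}\label{e:eta}
\|R^jv_s-v_{s+j}\|\le\eta:=C_1\|w\|/a\quad\text{for }s\in\Delta,\ 1\le j\le k .
\end{equation}
The function $p(s):=\|v_s\|$ satisfies $|p(s)-as|\le1$. In particular, $p\le101$ on $\Delta$. Define
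$$
\theta(s):=\frac{(as-100)^2}{2000},\qquad q(s):=p(s)e^{\theta(s)},\qquad s\in\Delta .
$$
We have $q(s)\le2e^5<300$ if $as\le1$, and $q(s)\le101e^{1/2000}<300$ if $as\ge99$, whereas $q(10/a)\ge9e^4>400$. Thus $q$ attains its maximum at a point $t$ with $1<at<99$. It follows that $t-1$ and $t+k-1$ belong to $\Delta$ and that $p(t)\ge9e^4e^{-5}>1$. Since $\theta$ is quadratic,
$$
\gamma:=(k-1)\theta(t-1)+\theta(t+k-1)-k\theta(t)=\frac{k(k-1)a^2}{2000}\in\left[\frac{a^2}{1000},1\right],
$$
and $q(t-1)^{k-1}q(t+k-1)\le q(t)^k$ turns into
$$
p(t-1)^{k-1}p(t+k-1)\le e^{-\gamma}p(t)^k .
$$
Now we apply \eqref{e:kpara} to $R$ and $v_{t-1}$. With \eqref{e:eta} and the convexity of $r\mapsto r^k$ on $[0,\infty)$ we get
$$
p(t)^k-kp(t)^{k-1}\eta\le\|Rv_{t-1}\|^k\le\big(p(t+k-1)+\eta\big)p(t-1)^{k-1}\le e^{-\gamma}p(t)^k+101^{k-1}\eta .
$$
Consequently,
$$
\frac{a^2}{2000}\le\frac\gamma2\le(1-e^{-\gamma})p(t)^k\le(k+1)\,101^{k-1}\,C_1\frac{\|w\|}{a},
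$$
and \eqref{e:goal} is proved.
\end{proof}

\begin{theorem}\label{t:beta}
Every $k$-paranormal operator in a Banach space has property $(\beta)$.
\end{theorem}
\begin{proof}
Let $T\in L(X)$ be $k$-paranormal, let $\calU\subset\C$ be open and let $K\subset\calU\setminus\{0\}$ be a closed disc of radius at most $1$. For a holomorphic function $f:\calU\to X$ set
$$
g:=(T-z)f,\qquad\veps:=\max_K\big(\|g\|+\|g'\|\big).
$$
Differentiation gives $(T-z)f'=f+g'$ and hence $(T-z)^2f'=g+(T-z)g'$. By Lemma \ref{l:chain} with $x=f'(z)$ there is a constant $C_1$, independent of $f$, such that
\begin{equation}\label{e:ff}
\|f(z)\|\le\veps+C_1\veps^{1/3}\|f'(z)\|^{2/3},\quad z\in K .
\end{equation}
Let $d(z)$ be the distance from $z$ to the boundary of $K$, and let $\mu:=\max_Kd^2\|f\|$. For an interior point $z$ of $K$, Cauchy's estimate on the circle with center $z$ and radius $d(z)/2$ yields $\|f'(z)\|\le8\mu/d(z)^3$. We insert this in \eqref{e:ff}, multiply by $d(z)^2\le1$ and obtain
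$$
\mu\le\veps+4C_1\veps^{1/3}\mu^{2/3}.
$$
By Young's inequality, $\mu\le C_2\veps$ with $C_2$ independent of $f$.

Now let $g_n=(T-z)f_n\to0$ locally uniformly in $\calU$. Then also $g_n'\to0$ locally uniformly. Since $K$ was arbitrary, the above estimate shows that $f_n\to0$ locally uniformly in $\calU\setminus\{0\}$. If $0\in\calU$, the convergence near $0$ follows from the maximum principle.
\end{proof}

An operator with property $(\beta)$ has Dunford's property (C), that is, its local spectral subspaces for closed sets are closed \cite{LN}. It has a non-trivial closed invariant subspace if its spectrum has interior points \cite{EP}. Moreover, quasi-similar operators with property $(\beta)$ have the same spectrum and the same essential spectrum \cite{P92,LN}. This gives the following corollary.

\begin{corollary}
A $k$-paranormal operator in a Banach space has property {\rm (C)}, and it has a non-trivial closed invariant subspace if its spectrum has interior points. Quasi-similar $k$-paranormal operators have equal spectra and equal essential spectra.
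\end{corollary}

\begin{remark}
Theorem \ref{t:beta} covers the $*$-paranormal operators in Hilbert spaces, which are defined by $\|T^*x\|^2\le\|T^2x\|\|x\|$. Indeed, they satisfy
$$
\|Tx\|^4\le\|T^*Tx\|^2\|x\|^2\le\|T^3x\|\,\|Tx\|\,\|x\|^2
$$
and are thus $3$-paranormal. We do not know whether Theorems \ref{t:putnam} and \ref{t:subscalar} have counterparts for $k\ge3$, or whether Theorem \ref{t:subscalar} holds in Banach spaces.
\end{remark}

\end{document}
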